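\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\title{Singular minimizers for the Alt--Phillips problem in seven dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\E}{\mathcal E_\gamma}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
For every $0\le\gamma<1$ and every $n\ge7$, we construct an axially symmetric minimizing cone with an isolated singularity for the Alt--Phillips energy $\int|\nabla u|^2+u^\gamma\mathbf 1_{\{u>0\}}$ in $\R^n$. The critical dimension is therefore at most seven for all these exponents, which is the best possible uniform bound. The proof needs no computer assistance, and includes the theorem of De Silva--Jerison as the case $\gamma=0$. In dimensions $3\le n\le 6$, the same cones become stable strictly before the radial cone does.
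\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The regularity theory of a variational free boundary problem is governed by its critical dimension, the first one in which a singular minimizing cone exists. For the Alt--Caffarelli problem \cite{AC}, minimizing cones are flat in dimension three by Caffarelli--Jerison--Kenig \cite{CJK}, in dimension four by Jerison--Savin \cite{JS}, and in dimensions five and six by the recent preprint \cite{OAI}. De Silva--Jerison \cite{DJ} found a singular one in dimension seven. We refer to \cite{FRsurvey} for a survey.

We study this question for the Alt--Phillips energy \cite{Ph,AP},
\[
 \E(u,B)=\int_B\left(|\nabla u|^2+u^\gamma\mathbf 1_{\{u>0\}}\right)dx,\qquad u\ge0,\qquad 0\le\gamma<1,
\]
whose cones are homogeneous of degree $\beta=\frac2{2-\gamma}$. Let $n^*(\gamma)$ be the least dimension in which there is a minimizing cone with singular free boundary. One has $n^*(\gamma)\ge3$ by \cite{AP}, and Fern\'andez-Real \cite{FR} proved that $n^*(\gamma)\ge4$ for $0<\gamma\le2/3$.

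The known upper bounds for $\gamma>0$ come from the radial cone, a multiple of $|x|^\beta$. Savin--Yu \cite{SY} proved that it is minimizing for $n\ge 3$ and $\gamma$ close to $1$. Carducci--Tortone \cite{CT} then found the exact range, which for $n\ge6$ is $\gamma\ge\frac2{n-2}$. The resulting bound on $n^*(\gamma)$ is about $2+2/\gamma$, and it diverges as $\gamma\downarrow0$. Our main result removes the dependence on $\gamma$. We write $x=(x',x_n)\in\R^{n-1}\times\R$.

\begin{thm}\label{thm:main}
For every $n\ge3$ and $0\le\gamma<1$ there is a classical cone $u_{n,\gamma}$ for the $\gamma$-Alt--Phillips problem in $\R^n$ (see Definition~\ref{def:cone}), depending only on $|x'|$ and $|x_n|$, such that
\[
 \{u_{n,\gamma}=0\}=\{|x_n|\ge t_0|x'|\}\qquad\text{for some }t_0\in(0,\infty).
\]
If $n\ge7$, then $u_{n,\gamma}$ is a global minimizer of $\E$ for every $0\le\gamma<1$. If $n=6$, it is a global minimizer for $2/3\le\gamma<1$.
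\end{thm}

For $\gamma=0$ and $n=7$ this is the theorem of \cite{DJ}, whose proof includes a computer-assisted step. Here everything reduces to inequalities for polynomials of low degree.

\begin{cor}\label{cor:main}
For every $0\le\gamma<1$ we have $n^*(\gamma)\le7$. For each $n\ge7$ there is a minimizer in $\R^n$ whose singular set is a subspace of dimension $n-7$, and whose contact set has positive density at every singular point.
\end{cor}

Since $n^*(0)=7$ by \cite{DJ,OAI}, it follows that
\[
 \max_{0\le\gamma<1}n^*(\gamma)=7.
\]

The cones $u_{n,\gamma}$ also limit how far flatness theorems for stable cones can go. For $3\le n\le6$, the radial cone is stable exactly when
\[
 \gamma\ge\gamma_n:=\frac{2(2\sqrt{n-1}-n+2)}{2\sqrt{n-1}-n+4},
\]
see \cite{SY,CT}, and below $\gamma_n$ no cone that is positive away from the origin is stable \cite[Proposition 3.2]{FR}. One could therefore hope that all stable cones are flat for $\gamma<\gamma_n$. This is false.

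\begin{thm}\label{thm:stable}
Let $3\le n\le6$. There is $\eps>0$ such that $u_{n,\gamma}$ satisfies the stability inequality \eqref{eq:stab} for all $\gamma_n-\eps\le\gamma<1$.
\end{thm}

We prove no new lower bound for $n^*(\gamma)$. In particular, we do not determine the exponent at which singular minimizers first appear in $\R^3$.

\medskip

Axially symmetric minimizing cones with contact set of positive density were first constructed for $\gamma>0$ by Savin--Yu \cite{SY}, for $n\ge4$ and $\gamma$ close to $1$, by matched asymptotics and foliations. They asked for which exponents such a construction is possible. Karakhanyan--Sanz-Perela \cite{KSP} excluded axially symmetric stable cones in low dimensions for small $\gamma$. For $\gamma=0$, further minimizing cones in dimensions $n\ge7$ were found by Firester--Tsiamis--Wang \cite{FTW}. For $\gamma$ close to $-2$, Zahl \cite{Za} constructed a singular minimizer in $\R^8$.

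\subsection{Ideas of the proof}
We work with the one-homogeneous function $v=\beta u^{1/\beta}$ and split its gradient as
\[
 \nabla v=N+vD
\]
for two vector fields defined on all of $\R^n$. Completing a square reduces minimality to pointwise inequalities for $N$ and $D$. This splitting, with $|N|=1$, is taken from \cite{Za}, and is in the spirit of the sub-calibrations of De Philippis--Paolini \cite{DP}. We observe that for $\gamma\ge0$ it suffices to have
\[
 |N|\ge1\qquad\text{in }\{v>0\}.
\]
As a result, $D$ can be chosen explicitly, and only a one-sided estimate on the unknown profile is needed.

For $\gamma\ge\frac2{n-3}$ we take $D$ to be a multiple of $x'/|x'|^2$. For smaller $\gamma$ this field must be corrected. The profile equation becomes a first-order system of Riccati type, and we obtain the estimate from two rational barriers that work for all $n\ge7$ at once. Inside the contact set we rotate $N$ until it is radial, as in Lawlor's criterion for minimal cones \cite{La}.

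Theorem~\ref{thm:stable} follows by multiplying a test function by the coordinates of the sphere, as in Hersch's eigenvalue estimate \cite{He}, and comparing with the derivatives of $v$.

Section~\ref{sec:prelim} fixes notation, and the cones are built in Section~\ref{sec:cone}. Section~\ref{sec:reduction} gives the minimality criterion, and Section~\ref{sec:profile} the estimates on the profile. Theorem~\ref{thm:main} is proved in Section~\ref{sec:fields}, and Theorem~\ref{thm:stable} in Section~\ref{sec:stable}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge3$, $0\le\gamma<1$, and
\[
 \beta=\frac2{2-\gamma},\qquad \alpha=\beta\gamma\in[0,2),\qquad b=\frac\alpha2=\beta-1 .
\]

\begin{defn}\label{def:cone}
A \emph{classical cone} is a continuous $\beta$-homogeneous function $u\ge0$ such that $\Om=\{u>0\}$ is a smooth domain away from the origin, $\Delta u=\frac\gamma2u^{\gamma-1}$ in $\Om$, and $|\nabla u|^2/u^\gamma\to1$ at $\partial\Om\setminus\{0\}$. It is a \emph{global minimizer} if $\E(u,B)\le\E(\bar u,B)$ for every ball $B$ and every $\bar u\ge0$ with $\bar u-u\in H^1_0(B)$.
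\end{defn}

\subsection{The transformed equation and stability}
With $v=\beta u^{1/\beta}$, the energy is
\begin{equation}\label{eq:energy}
 \beta^\alpha\,\E(u,B)=\int_{B\cap\{v>0\}}v^\alpha\left(|\nabla v|^2+1\right)dx,
\end{equation}
and the conditions on a classical cone become
\begin{equation}\label{eq:v}
 \Delta v=b\,\frac{1-|\nabla v|^2}{v}\quad\text{in }\Om,\qquad |\nabla v|=1\quad\text{on }\partial\Om\setminus\{0\}.
\end{equation}
For $\gamma>0$, the stability inequality of \cite{KSP}, which is the form of stability used in \cite{FR}, reads
\begin{equation}\label{eq:stab}
 \int_\Om v^\alpha\left(|\nabla\varphi|^2-Q\varphi^2\right)dx\ge0\quad\text{for all }\varphi\in C^1_c(\R^n\setminus\{0\}),\qquad Q=\frac{\Delta v}{v}.
\end{equation}

\subsection{Notation}
We set
\[
 \ell=n-2,\qquad c=\frac{\ell}{1+\alpha},\qquad \kappa=1-bc .
\]
Then $\kappa\le1$ and
\begin{equation}\label{eq:param}
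 \ell-c=2bc,\qquad c=\ell-2+2\kappa,\qquad \beta c=\frac{\ell+c}2=\ell-1+\kappa .
\end{equation}
For $n\ge6$, the condition $\kappa\le0$ is equivalent to $\gamma\ge\frac2{n-3}$.

Let $r=|x|$ and $\rho=|x'|$. Let $\theta$ be the latitude, so that $\rho=r\cos\theta$ and $x_n=r\sin\theta$, and put $t=\tan\theta$. The unit vectors in the directions of increasing $r$ and $\theta$ are $e_r$ and $e_\theta$. For functions $U,V$ of $\theta$,
\begin{equation}\label{eq:div}
 \dv\big(r^d(Ue_r+Ve_\theta)\big)=r^{d-1}\big((\ell+1+d)U+V'-\ell tV\big).
\end{equation}
Our cones and vector fields are symmetric under $x_n\mapsto-x_n$, so we describe them only for $\theta\ge0$.

\section{The axially symmetric cone}\label{sec:cone}

We look for a solution $v=\rho f(t)$. Its derivatives are $\partial_nv=f'$ and $\partial_\rho v=w:=f-tf'$. With $P=|\nabla v|^2=(f')^2+w^2$, the equation in \eqref{eq:v} leads to
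\begin{equation}\label{eq:f}
 (1+t^2)f''+\ell w=b\,\frac{1-P}{f},\qquad f(0)=h,\quad f'(0)=0 .
\end{equation}
Note that
\begin{equation}\label{eq:wP}
 w'=-tf'',\qquad P'=2f''(f'-tw).
\end{equation}
Let $h_*=\sqrt{b/(\ell+b)}$ and $h\in(h_*,1)$. Then $f''(0)<0$ and $P(0)<1$. As long as $f>0$ and $f''<0$, we have $f'<0$, $w\ge h$ and $P'>0$ for $t>0$.

We call $h$ \emph{steep} if there is $t_h>0$ such that $f>0$ and $f''<0$ on $[0,t_h]$, and $P(t_h)=1$. Since $P'(t_h)>0$, the steep values form an open set, on which $t_h$ is continuous. For $h=1$ we have $P>1$ for small $t>0$. Hence all $h<1$ close to $1$ are steep, and $t_h\to0$ as $h\uparrow1$. Define
\[
 h_0=\inf\{h>h_*:\ \text{all values in }(h,1)\text{ are steep}\}.
\]

\begin{prop}\label{prop:cone}
We have $h_0>h_*$, and $h_0-h_*$ is bounded away from zero locally uniformly in $\alpha\in(0,2)$. For $h=h_0$, the solution of \eqref{eq:f} has a first zero $t_0<\infty$, with $P(t_0)=1$ and
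\begin{equation}\label{eq:concave}
 P<1,\qquad -\ell\le(1+t^2)f''<0\qquad\text{on }[0,t_0).
\end{equation}
\end{prop}

\begin{proof}
If $b=0$, the equation is linear and $f=hf_1$. It gives $f_1''<0$ while $f_1>0$, so $f_1$ has a first zero $t_0$. The value $h_0$ is the one for which $P(t_0)=1$, and \eqref{eq:concave} follows. Assume from now on that $b>0$.

\medskip\noindent\textbf{Step 1:}
Call $h$ \emph{shallow} if $f''$ vanishes somewhere in the initial interval where $f>0$. At the first such point, \eqref{eq:f} gives $P<1$, so a shallow value is not steep. Differentiating \eqref{eq:f} and using \eqref{eq:wP}, we find at that point
\[
 (1+t^2)f'''=-b(1-P)f'/f^2>0 .
\]
Thus the shallow values form an open set.

\medskip\noindent\textbf{Step 2:}
We show that all $h>h_*$ close to $h_*$ are shallow. For $h=h_*$ the solution is constant. The function $y=-\partial_hf'|_{h=h_*}$ satisfies $y(0)=0$, $y'(0)>0$ and
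\[
 (1+t^2)y''-(\ell+\alpha-2)ty'+\ell y=0 .
\]
Suppose that $y'\ge0$ on $(0,\infty)$. Then $z=ty'/y\ge0$ satisfies $z(0)=1$ and
\[
 tz'=z(1-z)+\frac{t^2}{1+t^2}\big((\ell+\alpha-2)z-\ell\big).
\]
As $\alpha<2$, we have $y''<0$, and so $z<1$, for small $t>0$. The right-hand side is negative at $z=1$, so $z<1$ for all $t>0$. As $t\to\infty$, the right-hand side converges uniformly for $z\in[0,1]$ to
\[
 -(1-z)(\ell-z)-(2-\alpha)z,
\]
which has a negative maximum on $[0,1]$. This forces $z$ to become negative, a contradiction.

Hence $y'(t_*)<0$ for some $t_*$. By smooth dependence on $(h,\alpha)$, we get $f>0$ on $[0,t_*]$ and $f''(t_*)>0$ for small $h-h_*>0$, locally uniformly in $\alpha$. This proves the first assertion.

\medskip\noindent\textbf{Step 3:}
By openness, $h_0$ is neither steep nor shallow. So $f''<0$ and $P<1$ as long as $f>0$, and \eqref{eq:f} gives $(1+t^2)f''\ge-\ell w\ge-\ell$. By concavity, $f$ vanishes at a finite $t_0$. If $P(t_0)<1$, then \eqref{eq:f} would give $f''\to+\infty$ at $t_0$. Thus $P(t_0)=1$.
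\end{proof}

For $h=h_0$, we set $v=\rho f(|t|)$ for $|t|<t_0$ and $v=0$ elsewhere, and we define
\[
 u_{n,\gamma}=(v/\beta)^\beta,\qquad \theta_0=\arctan t_0 .
\]
This is a classical cone, and $r|D^2v|$ is bounded in $\Om$ by \eqref{eq:concave}.

\section{A reduction on minimality}\label{sec:reduction}

Identity \eqref{eq:square} below is that of \cite[Lemma 4.1]{Za}, without the restriction $|N|=1$.

\begin{prop}\label{prop:criterion}
Let $u$ be a classical cone with $v$ Lipschitz. Let $N\in L^\infty$ and $D\in L^2_{\rm loc}$ be vector fields on $\R^n$ whose distributional divergences are in $L^1_{\rm loc}$, and set
\[
 J=\dv N+(1+\alpha)N\cdot D,\qquad K=-\dv D-\beta|D|^2 .
\]
Assume that, almost everywhere,
\begin{enumerate}[label=(\roman*)]
\item $K\ge0$ in $\R^n$;
\item $N+vD=\nabla v$ and $|N|\ge1$ in $\Om$;
\item $|N|\le1$ and $J\le0$ in $\R^n\setminus\Om$.
\end{enumerate}
Then $u$ is a global minimizer.
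\end{prop}

\begin{proof}
Let $\bar u$ be a competitor in a ball $B$, and $\bar v=\beta\bar u^{1/\beta}$. Truncating at $\max_{\overline B}u$ does not increase the energy, so we may assume that $\bar u$ is bounded. Then $\bar v^{1+\alpha}$ and $\bar v^{2+\alpha}$ belong to $H^1\cap L^\infty(B)$, since they are multiples of $\bar u^{1+\gamma/2}$ and $\bar u^2$. Put
\[
 Z[\bar v]=\frac2{1+\alpha}\,\bar v^{1+\alpha}N+\frac1\beta\,\bar v^{2+\alpha}D .
\]
By mollification, the product rule applies to $\dv Z[\bar v]$, and $\int_B\dv Z[\bar v]=\int_B\dv Z[v]$. Expanding the square, we obtain almost everywhere
\begin{equation}\label{eq:square}
 \bar v^\alpha(|\nabla\bar v|^2+1)\mathbf 1_{\{\bar v>0\}}
 =\bar v^\alpha|\nabla\bar v-N-\bar vD|^2\mathbf 1_{\{\bar v>0\}}+\dv Z[\bar v]+R(x,\bar v),
\end{equation}
where $R(x,0)=0$ and
\[
 R(x,s)=(1-|N|^2)s^\alpha-\frac{2J}{1+\alpha}s^{1+\alpha}+\frac K\beta s^{2+\alpha}\qquad\text{for }s>0 .
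\]
The square vanishes for $\bar v=v$. By \eqref{eq:energy}, it is therefore enough to show that $R(x,s)\ge R(x,v(x))$ for all $s\ge0$.

Outside $\Om$ this is immediate from (i) and (iii). In $\Om$, substituting $\nabla v=N+vD$ in \eqref{eq:v} gives
\[
 J=vK-b\,\frac{|N|^2-1}{v},
\]
and consequently
\[
 \partial_sR(x,s)=s^{\alpha-1}(s-v)\Big(2Ks+\alpha\,\frac{|N|^2-1}{v}\Big).
\]
By (i) and (ii), the minimum over $s>0$ is attained at $s=v$. Finally, $\lim_{s\downarrow0}R(x,s)$ equals $0$ if $\alpha>0$, and equals $1-|N|^2\le0$ if $\alpha=0$. In both cases $R(x,v)\le0=R(x,0)$.
\end{proof}

\begin{remark}
For the radial cone, $v=r\sqrt{b/(\ell+\beta)}$, the choice $D=-\frac\ell\beta\frac{x}{r^2}$ gives $K=0$, and $|N|\ge1$ becomes $\gamma\ge\frac2{n-2}$. For $n\ge6$ the criterion thus recovers the full range of \cite{CT}.
\end{remark}

\section{Estimates for the profile}\label{sec:profile}

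For a solution of \eqref{eq:f}, write $\rho f(t)=r\psi(\theta)$. Except on $f$, primes now denote derivatives in $\theta$. We have $P=\psi^2+(\psi')^2$ and
\[
 \psi''-\ell t\psi'+(\ell+1+b)\psi=b\,\frac{1-(\psi')^2}{\psi}.
\]
Introduce
\[
 C=ct\psi-\psi',\qquad \sigma=\frac C\psi,\qquad a=\frac{1-C^2}{\psi^2},\qquad M=\ell+1+b+c+c\kappa t^2 .
\]
Since $\psi=f\cos\theta$, wherever $f'\le0$ we have
\begin{equation}\label{eq:sigma}
 C\ge-\psi'\ge0,\qquad \sigma\ge(1+c)t .
\end{equation}
The condition $|N|\ge1$ will follow from an upper bound on $a$.

\begin{lem}\label{lem:system}
Where $\psi>0$,
\begin{equation}\label{eq:riccati}
 \sigma'=M-ba+\sigma(\sigma-ct).
\end{equation}
Moreover, for any $C^1$ function $A(\theta)$, the quantity $E=\psi^2(a-A)=1-C^2-A\psi^2$ satisfies
\begin{equation}\label{eq:E}
 E'=2b\sigma E+2\psi^2F,\qquad F:=\sigma(\beta A-M)-ctA-\tfrac12A' .
\end{equation}
\end{lem}

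\begin{proof}
Inserting $\psi'=ct\psi-C$ in the equation for $\psi$, we find
\[
 C'=(\ell-c-2bc)tC+\big(\ell+1+b+c+c(1+c-\ell+bc)t^2-ba\big)\psi .
\]
By \eqref{eq:param}, this says that $C'=(M-ba)\psi$. Both identities now follow from $\psi'=(ct-\sigma)\psi$.
\end{proof}

When $\kappa\le0$, a constant bound is enough.

\begin{prop}\label{prop:large}
If $\kappa\le0$ and $h=h_0$, then $a\le(1+c)^2$ on $[0,\theta_0)$.
\end{prop}

\begin{proof}
For $A=(1+c)^2$, \eqref{eq:param} gives
\[
 \beta A-M=c(1+c)-c\kappa(1+t^2)\ge c(1+c).
\]
Hence $F\ge0$ by \eqref{eq:sigma}. If $E$ were positive at some point, \eqref{eq:E} would make it nondecreasing from there on. But $\psi(\theta_0)=0$ and $C(\theta_0)=1$, so $E(\theta_0)=0$.
\end{proof}

In the rest of this section, $\ell\ge5$ and $0<\kappa\le1$. Define
\[
 m=c-\frac\ell2=\frac\ell2-2+2\kappa,\qquad X=mt^2,\qquad t_1=m^{-1/2},\qquad \theta_1=\arctan t_1 .
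\]
Thus $0\le\theta\le\theta_1$ corresponds to $0\le X\le1$. Since $(1+\kappa)m-c\kappa=(\frac\ell2-2)(1-\kappa)\ge0$, we have
\begin{equation}\label{eq:ck}
 c\kappa t^2\le(1+\kappa)X .
\end{equation}
Our barriers are
\begin{equation}\label{eq:barriers}
 A=1+c\Big(\frac72-\frac{11}{10}X\Big),\qquad \sigma_*=t\Big(p+\frac q{1-X}\Big),
\end{equation}
where $p=\ell-\frac52+\frac32\kappa$ and $q=2+2m=\ell-2+4\kappa$.

\begin{lem}\label{lem:barriers}
On $[0,\theta_1)$ the following hold:
\begin{enumerate}[label=(\alph*)]
\item $\sigma_*'\le M-bA+\sigma_*(\sigma_*-ct)$;
\item $F\ge0$ at every point where $\sigma\ge\sigma_*$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $Y=(1-X)^{-1}\ge1$. We have
\[
 M-bA\ge\ell+1+c-\tfrac72(1-\kappa)=p+q,\qquad \sigma_*'=(1+t^2)\big(p+q(2Y^2-Y)\big),
\]
and $2Y^2-Y-1=mt^2(2Y^2+Y)$. Therefore
\begin{align*}
 M-bA+\sigma_*(\sigma_*-ct)-\sigma_*'
 &\ge t^2\big[p(p-c-1)+q(2p-c+1-m)Y+q(q-2-2m)Y^2\big]\\
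 &=\frac{t^2}2\big[q(\ell-2\kappa)Y-(3+\kappa)p\big].
\end{align*}
The last bracket is smallest at $Y=1$. There it is a concave function of $\kappa$, equal to $\ell^2-5\ell+\frac{15}2$ at $\kappa=0$ and to $\ell(\ell-4)$ at $\kappa=1$. So it is positive.

(b) By \eqref{eq:param} and \eqref{eq:ck},
\[
 \beta A-M=(\ell-1+\kappa)\Big(\frac32-\frac{11}{10}X\Big)-c\kappa t^2\ge\frac32(\ell-1+\kappa)(1-X)+eX,
\]
where $e=\frac15(2\ell-7-3\kappa)\ge0$. Also, $-\frac12A'=\frac{11}{10}ct(m+X)$. If $\sigma\ge\sigma_*$, it follows that
\[
 F\ge t\Big[\frac32(\ell-1+\kappa)\big(p(1-X)+q\big)+e(p+q)X-cA+\frac{11}{10}c(m+X)\Big].
\]
The bracket is affine in $X$. Its values $F_0$ at $X=0$ and $F_1$ at $X=1$ satisfy
\begin{align*}
 20F_0&=\ell^2-\ell-17+\kappa(11\ell+44-27\kappa),\\
 20F_1&=9\ell^2-54\ell+78+\kappa(44\ell-68-50\kappa).
\end{align*}
Both are positive for $\ell\ge5$ and $0\le\kappa\le1$.
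\end{proof}

We propagate these barriers along the shooting parameter.

\begin{prop}\label{prop:small}
If $\ell\ge5$, $0<\kappa\le1$ and $h=h_0$, then $\theta_0\le\theta_1$, and $a\le A$ on $[0,\theta_0)$.
\end{prop}

\begin{proof}
For $h\in(h_0,1)$ put $\theta_h=\arctan t_h$. Let $I$ be the set of such $h$ for which $\theta_h<\theta_1$ and $a<A$ on $[0,\theta_h]$. This set is open. It contains all $h$ near $1$, since $\theta_h\to0$ and $a\to1$ on $[0,\theta_h]$ as $h\uparrow1$.

Let $h\in(h_0,1)$ be in the closure of $I$, so that $\theta_h\le\theta_1$ and $a\le A$ on $[0,\theta_h]$. We have $\sigma(0)=\sigma_*(0)=0$. By \eqref{eq:riccati}, Lemma~\ref{lem:barriers}(a) and comparison, $\sigma\ge\sigma_*$ on $[0,\theta_h)$. Since $\sigma$ is bounded on $[0,\theta_h]$ and $\sigma_*$ blows up at $\theta_1$, we get $\theta_h<\theta_1$.

By Lemma~\ref{lem:barriers}(b), $F\ge0$ on $[0,\theta_h]$. If $a=A$ at some point of this interval, \eqref{eq:E} gives $E(\theta_h)\ge0$. But $P=1$ at $\theta_h$, so \eqref{eq:sigma} gives $a\le1<A$ there. Hence $h\in I$, and we conclude that $I=(h_0,1)$.

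Finally, let $h\downarrow h_0$. The solutions converge locally uniformly on $[0,\theta_0)$, together with their derivatives. Since $P<1$ there for the limit, $\liminf\theta_h\ge\theta_0$, and the claim follows.
\end{proof}

\section{Construction of the vector fields}\label{sec:fields}

Let $n\ge6$, and let $v=r\psi$ be the cone of Section~\ref{sec:cone}. For functions $k$, $\eta$, $\chi$ of $\theta$ to be chosen, set
\[
 D=\frac1r\big((ct+\eta)e_\theta-ke_r\big),\qquad
 N=\begin{cases}
 (1+k)\psi\,e_r-(C+\eta\psi)\,e_\theta,&0\le\theta<\theta_0,\\
 -\sin\chi\,e_r-\cos\chi\,e_\theta,&\theta_0\le\theta<\frac\pi2 .
 \end{cases}
\]
Then $N+vD=\nabla v$ in $\Om$, and $|N|=1$ outside $\Om$.

In all our choices, $k$ is bounded, $\chi$ is Lipschitz, $\eta$ is a Lipschitz function of $t$, and $\eta(0)=\chi(\theta_0)=0$. So the $e_\theta$-components of $N$ and $D$ are continuous in $\theta$ and vanish at $\theta=0$. A jump of $k$ affects only the radial components, and does not contribute to the divergences. Moreover, $N$ is bounded, and
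\[
 |D|+|\dv N|=O(\rho^{-1}),\qquad |\dv D|=O(\rho^{-2}).
\]
As the axis has codimension $n-1\ge5$, it does not contribute either, and the integrability assumptions of Proposition~\ref{prop:criterion} hold.

From \eqref{eq:div} and \eqref{eq:param} we obtain
\begin{align}
 r^2K&=\ell k-\beta k^2-c(1+\kappa t^2)-\eta'-ct\eta-\beta\eta^2,\label{eq:K}\\
 rJ&=-(1+\alpha)\eta\cos\chi-\big(\ell+1-(1+\alpha)k-\chi'\big)\sin\chi&&\text{outside }\Om.\label{eq:J}
\end{align}
In $\Om$ we have $C\ge0$, so
\begin{equation}\label{eq:N}
 |N|\ge1\qquad\text{wherever}\quad\eta\ge0\quad\text{and}\quad(1+k)^2\ge a .
\end{equation}

The next two lemmas treat the case $\kappa>0$, on either side of $\theta_1$.

\begin{lem}\label{lem:inner}
Let $\ell\ge5$ and $0<\kappa\le1$, and let $A$ be as in \eqref{eq:barriers}. There are smooth functions $k$ and $\eta\ge0$ on $[0,\theta_1]$ such that $\eta(0)=\eta(\theta_1)=0$, $(1+k)^2\ge A$ and $K\ge0$.
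\end{lem}

\begin{proof}
We regard $c\in[\ell-2,\ell]$ as the parameter. If $k$ is affine in $c$, then
\[
 \beta k^2=\frac{k^2}2+\frac{\ell k^2}{2c}
\]
is convex in $c$.

Suppose first that $\ell\ge6$, and take $k=1+\frac c2$ and $\eta=0$. Then $(1+k)^2\ge1+\frac72c\ge A$, because $c^2-6c+12>0$. By \eqref{eq:ck},
\[
 r^2K\ge\ell k-\beta k^2-c-2 .
\]
The right-hand side is concave in $c$. It equals $\frac14(\ell-6)(\ell+2)$ at $c=\ell$, and $\frac{\ell(\ell^2-7\ell+8)}{4(\ell-2)}$ at $c=\ell-2$. Both values are nonnegative.

Now let $\ell=5$, so that $3\le c\le5$, $m=c-\frac52$ and $1+\kappa=\frac{c-1}2$. Take
\[
 k=1+\frac A8,\qquad \eta=\frac4{25}\,mt(1-X).
\]
Then $(1+k)^2=(2+A/8)^2\ge A$. Since $\beta m=\frac14(2c+5-25/c)\le\frac52$ and $X(1-X)^2\le\frac4{27}$, we have $\beta\eta^2\le\frac1{100}$. Hence \eqref{eq:K} and \eqref{eq:ck} give
\[
 r^2K\ge5k-\beta k^2-c-\frac{c-1}2X-\frac4{25}\big[(m+X)(1-3X)+cX(1-X)\big]-\frac1{100}.
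\]
For fixed $X\in[0,1]$ the right-hand side is concave in $c$, so it suffices to check the endpoints. For $c=3$ we have $\beta=\frac43$ and $k=\frac{39}{16}-\frac{33}{80}X$, and the right-hand side is at least
\[
 1.17-0.79X>0 .
\]
For $c=5$ we have $\beta=1$ and $k=\frac{53}{16}-\frac{11}{16}X$, and it is at least
\[
 0.17-0.65X+0.8X^2,
\]
which has negative discriminant.
\end{proof}

\begin{lem}\label{lem:outer}
Let $\ell\ge5$ and $0<\kappa\le1$. For $\theta_1<\theta<\frac\pi2$, set
\[
 k=\frac{c(1-\kappa)}{\ell-1},\qquad \eta=-c\kappa(t-t_1),\qquad \chi=\min\Big\{3(\theta-\theta_1),\frac\pi2\Big\}.
\]
Then $K\ge0$ and $J\le0$ in this region.
\end{lem}

\begin{proof}
By \eqref{eq:K},
\[
 r^2K=k(1-\beta k)+|\eta|(ct-\beta|\eta|).
\]
Both terms are nonnegative, since
\[
 \beta k=\frac{(\ell-1+\kappa)(1-\kappa)}{\ell-1}\le1,\qquad \beta\kappa=(1+b)(1-bc)\le1 .
\]

The region lies outside $\Om$ by Proposition~\ref{prop:small}, so $J$ is given by \eqref{eq:J}. As $\ell\ge5$,
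\[
 \ell+1-(1+\alpha)k-\chi'\ge\ell-2-\frac54(1-\kappa)\ge\frac\ell{20}(7+5\kappa).
\]
Thus $J<0$ where $\chi=\frac\pi2$. For $\theta_1<\theta<\theta_1+\frac\pi6$, it remains to show that
\begin{equation}\label{eq:turn}
 \frac{20\kappa}{7+5\kappa}\,(t-t_1)\le\tan\chi .
\end{equation}
Let $s=\tan(\theta-\theta_1)\in(0,1/\sqrt3)$, and note that $t_1^2\le\frac2{1+4\kappa}\le2$. The addition formulas give
\[
 t-t_1=\frac{(1+t_1^2)s}{1-t_1s},\qquad \tan\chi=\frac{s(3-s^2)}{1-3s^2}\ge\frac{3s}{1-\frac83s^2}.
\]
So \eqref{eq:turn} follows from
\begin{equation}\label{eq:turn2}
 3(1-t_1s)-L\Big(1-\frac83s^2\Big)\ge0,\qquad L:=\frac{20\kappa(1+t_1^2)}{7+5\kappa}.
\end{equation}
If $\kappa\ge\frac14$, then $t_1\le1$ and
\[
 L\le\frac{20\kappa(3+4\kappa)}{(7+5\kappa)(1+4\kappa)}\le\frac73,
\]
the last inequality being equivalent to $(\kappa-1)(100\kappa+49)\le0$. The left-hand side of \eqref{eq:turn2} is then at least $\frac23-3s+\frac{56}9s^2>0$.

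If $\kappa\le\frac14$, then $\kappa(1+t_1^2)\le\frac12$, so $L\le2$. The left-hand side is then at least $1-3\sqrt2\,s+\frac{16}3s^2>0$.
\end{proof}

We can now prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The cone is given by Proposition~\ref{prop:cone}. We verify the hypotheses of Proposition~\ref{prop:criterion}.

Suppose that $n\ge6$ and $\kappa\le0$, which includes the case $n=6$, $\gamma\ge2/3$. Take $k=c$ and $\eta=\chi=0$. Then $r^2K=-c\kappa(1+t^2)\ge0$ by \eqref{eq:K}, and $J=0$ outside $\Om$ by \eqref{eq:J}. Proposition~\ref{prop:large} and \eqref{eq:N} give $|N|\ge1$ in $\Om$.

Suppose that $n\ge7$ and $\kappa>0$, so that $\theta_0\le\theta_1$ by Proposition~\ref{prop:small}. On $[0,\theta_1]$ take $k$ and $\eta$ from Lemma~\ref{lem:inner}, and $\chi=0$. Beyond $\theta_1$ use Lemma~\ref{lem:outer}. Then $K\ge0$ everywhere. Proposition~\ref{prop:small} and \eqref{eq:N} give $|N|\ge1$ in $\Om$. Finally, $rJ=-(1+\alpha)\eta\le0$ on $(\theta_0,\theta_1)$, and $J\le0$ beyond $\theta_1$ by Lemma~\ref{lem:outer}.
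\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The free boundary of $u_{7,\gamma}$ is a double cone, singular exactly at the origin, where the contact set has positive density. Extend $u_{7,\gamma}$ to $\R^7\times\R^{n-7}$, independently of the last variables. The extension is a minimizer: discard the derivatives of a competitor in the last variables, and apply Theorem~\ref{thm:main} on each slice.
\end{proof}

\section{Stability below the radial threshold}\label{sec:stable}

Let $n\ge3$ and $\gamma>0$. On $\Om_S=\Om\cap\mathbb S^{n-1}$, with $\nabla$ now the spherical gradient, put
\[
 \mathcal Q(\varphi)=\int_{\Om_S}\psi^\alpha\left(|\nabla\varphi|^2-Q\varphi^2\right).
\]
By Hardy's inequality in the radial variable, \eqref{eq:stab} holds as soon as
\begin{equation}\label{eq:hardy}
 \mathcal Q(\varphi)\ge-\frac{(n-2+\alpha)^2}4\int_{\Om_S}\psi^\alpha\varphi^2\qquad\text{for all Lipschitz }\varphi .
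\end{equation}
At $\omega\in\Om_S$ we have $\partial_iv=\lambda\,\omega_i$ for $i<n$ and $\partial_nv=-\nu\,\omega_n$, where
\[
 \lambda=\frac w{\cos\theta},\qquad \nu=-\frac{f'}{\sin\theta}.
\]
By \eqref{eq:concave}, both functions are positive and Lipschitz on $\overline{\Om_S}$. Set
\[
 y=\cos^2\theta\,(\log\lambda)'+\sin^2\theta\,(\log\nu)',\qquad W=\sin^2\theta\cos^2\theta\,\big|(\log(\lambda/\nu))'\big|^2 .
\]

\begin{lem}\label{lem:hersch}
For every Lipschitz function $\varphi$,
\[
 \mathcal Q(\varphi)+(n-1)\int_{\Om_S}\psi^\alpha\varphi^2=\int_{\Om_S}\psi^\alpha\left(|\nabla\varphi-\varphi\,y\,e_\theta|^2+W\varphi^2\right).
\]
\end{lem}

\begin{proof}
Differentiating \eqref{eq:v} shows that the zero-homogeneous functions $v_i=\partial_iv$ solve
\[
 \dv(\psi^\alpha\nabla v_i)+\psi^\alpha Qv_i=0\qquad\text{on }\Om_S .
\]
Hence $\mathcal Q(v_i\zeta)=\int\psi^\alpha v_i^2|\nabla\zeta|^2$ for Lipschitz $\zeta$. There is no boundary term, because $\alpha>0$ and $\nabla v_i$ is bounded. Take $\zeta=\varphi/\lambda$ for $i<n$ and $\zeta=-\varphi/\nu$ for $i=n$, and add:
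\[
 \sum_{i=1}^n\mathcal Q(\omega_i\varphi)=\int_{\Om_S}\psi^\alpha\left(\cos^2\theta\,|\nabla\varphi-\varphi\nabla\log\lambda|^2+\sin^2\theta\,|\nabla\varphi-\varphi\nabla\log\nu|^2\right).
\]
On the left, use $\sum_i|\nabla(\omega_i\varphi)|^2=|\nabla\varphi|^2+(n-1)\varphi^2$. On the right, complete the square.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
The condition $\gamma\ge\gamma_n$ is equivalent to $n-1\le(n-2+\alpha)^2/4$. In that range, \eqref{eq:hardy} follows directly from Lemma~\ref{lem:hersch}.

It remains to show that every sequence of exponents increasing to $\gamma_n$ has a subsequence along which \eqref{eq:hardy} holds. By Proposition~\ref{prop:cone}, along a subsequence the values $h_0$ converge to a limit larger than $h_*$. The profiles then converge smoothly on some interval $[0,t_*]$ to a positive solution $\bar f$ of \eqref{eq:f} with $\bar f''<0$. By concavity, $|f'|$ is uniformly bounded below on $[t_*,t_0]$, and $t_0$ is uniformly bounded. Together with \eqref{eq:concave} and $w\ge h_0$, this shows that $y$ is uniformly bounded.

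We claim that the limit of $W$ does not vanish identically on $[0,t_*]$. Otherwise $t(\bar f-t\bar f')/\bar f'$ would be constant, and $\bar v^2=\rho^2\bar f^2$ would be a quadratic polynomial. Since
\[
 \tfrac12\Delta(\bar v^2)=b+(1-b)|\nabla\bar v|^2
\]
and $b<1$, the function $|\nabla\bar v|^2$ would be constant. This contradicts \eqref{eq:wP}. Hence $W$ is uniformly positive on a fixed interval $I\subset(0,\arctan t_*)$.

Write $\varphi=\zeta\exp\int_0^\theta y$. The weight $\mu=\psi^\alpha\cos^\ell\theta$ is decreasing on $[0,\theta_0]$, is at most $1$, and is uniformly positive on $I$. Along each meridian we therefore have, for $\theta'\in I$ and $0\le\theta<\theta_0$,
\[
 \mu(\theta)\zeta(\theta)^2\le2\zeta(\theta')^2+C_0\int_0^{\theta_0}\mu\,(\partial_\theta\zeta)^2,
\]
with $C_0$ uniform along the subsequence. Integrate in $\theta$, in $\theta'$ and over the meridians, and do the same in the lower hemisphere. As $y$ is bounded, the right-hand side in Lemma~\ref{lem:hersch} is at least $\delta\int_{\Om_S}\psi^\alpha\varphi^2$, with $\delta>0$ uniform. Thus
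\[
 \mathcal Q(\varphi)\ge-(n-1-\delta)\int_{\Om_S}\psi^\alpha\varphi^2 .
\]
Since $(n-2+\alpha)^2/4\to n-1$, inequality \eqref{eq:hardy} holds from some term of the subsequence on.
\end{proof}

\end{document}
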